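\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\def\re{\mathrm{Re}\,}
\def\im{\mathrm{Im}\,}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\A{\mathcal{A}}
\def\rr{\mathbf{r}}

\begin{document}
\title[The Boutroux ansatz for soliton equations]{The Boutroux ansatz for the sine-Gordon and nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Boutroux ansatz, known for Painlev\'e transcendents, holds for soliton equations without self-similarity. Let smooth Cauchy data for the sine-Gordon equation or the focusing nonlinear Schr\"odinger equation agree, on the two sides of a bounded interval, with two arbitrary finite-gap solutions. Then along every ray $x/t\to\xi$, inside the light cone in the former case, the solution is asymptotically finite-gap. Its spectral curve satisfies the Boutroux equations, is uniquely determined, and is continuous in $\xi$. No genericity is assumed, and transition zones are included. The results follow from a theorem on Riemann--Hilbert problems whose monodromy data depend on the spectral parameter.
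\end{abstract}
\maketitle

\section{Introduction}\label{sc1}
The complex sine-Gordon, or Pohlmeyer--Lund--Regge, system is
\begin{equation}\label{1.1}
Q_T=\tfrac14[\sigma_3,S],\quad S_X=[Q,S],\qquad X=\tfrac12(t+x),\quad T=\tfrac12(t-x),
\end{equation}
where $Q$ is off-diagonal and skew-Hermitian, and $S$ is traceless and Hermitian with $S^2=I$. It is the compatibility condition of
\begin{equation}\label{1.2}
\Psi_X=(\tfrac i2\lambda\sigma_3+Q)\Psi,\qquad \Psi_T=\tfrac i2\lambda^{-1}S\Psi .
\end{equation}
For $Q=\frac i2u_X\sigma_1$ and $S=\sigma_3\cos u+\sigma_2\sin u$ it becomes the sine-Gordon equation $u_{tt}-u_{xx}+\sin u=0$. The focusing nonlinear Schr\"odinger equation
\begin{equation}\label{1.3}
iq_t+q_{xx}+2|q|^2q=0
\end{equation}
is the compatibility condition of
\begin{equation}\label{1.4}
\Psi_x=\mathcal U\Psi,\quad \Psi_t=\bigl(2\lambda\,\mathcal U+i\sigma_3(Q_x+|q|^2)\bigr)\Psi,\quad
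\mathcal U=-i\lambda\sigma_3+Q,\quad Q=\begin{pmatrix}0&q\\-\bar q&0\end{pmatrix}.
\end{equation}

Similarity solutions of the complexified equations are the complete third and the fourth Painlev\'e transcendents \cite{JM}. Near infinity a general Painlev\'e transcendent behaves like an elliptic function whose modulus is fixed by the Boutroux equations. This is the Boutroux ansatz \cite{Bou}, \cite{Kit}, \cite{FIKN}. Shimomura \cite{Sh} proved it for the complete third equation, with a modulus $A_\phi$ depending only on the direction $\phi$. His proof applies WKB analysis to a linear differential equation in $\lambda$, which exists because the monodromy data are constant.

For a solution of the Cauchy problem the monodromy data are replaced by scattering data. These depend on $\lambda$, and there is no such differential equation. Nevertheless it has been expected since \cite{GP} that a solution joining two different wave trains resolves into modulated finite-gap waves; for \eqref{1.3} see Bikbaev \cite{Bik}. Rigorous proofs need a $g$-function \cite{DVZ}, that is, a solution of Boutroux equations which also satisfies global sign conditions. When the Lax operator is self-adjoint the spectrum is real and much is known, see for example \cite{MT}. It is not self-adjoint for \eqref{1.1} and \eqref{1.3}, and $g$-functions have been found case by case. For \eqref{1.3} we mention the shock problem \cite{BV}, a plane wave next to the vacuum \cite{BKS}, and a perturbed plane wave \cite{BM}. For two general plane waves, Boutet de Monvel, Lenells and Shepelsky \cite{BLS1} described scenarios with curves of genus up to three, and treated a sector of genus three in \cite{BLS2}. Decaying solutions of the sine-Gordon equation are treated in \cite{CVZ}. Related existence theorems for $S$-curves and Boutroux curves are given in \cite{KR}, \cite{Be}, \cite{EO}. We know of no earlier result covering all rays for arbitrary finite-gap backgrounds.

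In this paper we prove such a result for \eqref{1.1} and \eqref{1.3}. The two backgrounds may have any genera and may carry solitons, and the data between them are of any size. The statements are given in Section \ref{sc2}. They follow from a general theorem: a $2\times2$ Riemann--Hilbert problem with $\lambda$-dependent data and a large parameter produces its own $g$-function, and its solution satisfies, away from poles, a rational differential equation in $\lambda$ in the limit. Section \ref{sc3} puts the two Cauchy problems into this form. In Section \ref{sc4} the $g$-function is obtained as the growth rate of the wave function. In Section \ref{sc5} we bound the number of zeros not accounted for by the $g$-function; this replaces all local parametrices at turning points. The main theorems are proved in Section \ref{sc7}, and the last section studies the curve and recovers the modulus $A_\phi$.

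We use two results of potential theory, due to Eremenko, Fuglede and Sodin and to Tolsa, which are stated where they are needed. Several ideas come from elsewhere. Normalising the wave function at one point is taken from \cite{BiMi}, and Section \ref{ssc3.2} is a form of Krichever's d'Alembert formula \cite{Kr}. Section \ref{sc4} treats, in elementary terms, a harmonic map into a tree; compare \cite{GS}, \cite{CTV}, \cite{KNPS}. The maximum principle was used for Pad\'e polynomials by Suetin \cite{Su}, and Wronskians were used to count their spurious zeros by Nuttall \cite{Nu}. Holomorphic motions, which underlie Lemma \ref{lem5.1}, were used for moving targets by Yamanoi \cite{Ya}.

Our notation is as follows.

(1) $\sigma_1,\sigma_2,\sigma_3$ denote the Pauli matrices, $\|\cdot\|$ the Euclidean or operator norm, and $\partial$ the derivative $\frac12(\partial_{\re\lambda}-i\partial_{\im\lambda})$.

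(2) $f\ll g$ means $f=O(|g|)$.

(3) Subsequences are not relabelled.

\section{Main results}\label{sc2}
\subsection{Monodromy data}\label{ssc2.1}
Let $\Theta(\lambda)$ be a rational function whose set of poles $P$ contains $\infty$, and let $E\subset\C\setminus P$ be finite. Near $p\in P$ we use the coordinate $\zeta=\lambda-p$ or $\zeta=\lambda^{-1}$. If the pole has order $d=d_p$, the leading term of $\Theta$ is real on $2d$ rays $\ell_j$, $j\in\mathbb Z/2d\mathbb Z$. Let $\Sigma_j$ be the closed sector between $\ell_j$ and $\ell_{j+1}$ in a small punctured disc.

By \emph{monodromy data} we mean $SL_2(\C)$-valued functions $C_j=C_{p,j}(\lambda)$, holomorphic in sectors slightly wider than $\Sigma_j$, with two properties.

(M1) In a sector around $\ell_j$ the matrix $C_{j-1}^{-1}C_j$ is unipotent. It is upper triangular if $\re\Theta\to-\infty$ on $\ell_j$ and lower triangular otherwise, and $\log\|C_{j-1}^{-1}C_j\|\ll|\zeta|^{-d}$.

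(M2) The line spanned by any column of any $C_j$, regarded as a map into $P^1(\C)$, continues analytically along every path in $\C\setminus(P\cup E)$, with at most algebraic singularities at $E$.

These continuations are called \emph{branches}. The column shared by $C_{j-1}$ and $C_j$ is called \emph{recessive} on $\ell_j$.

Let $t_k\to+\infty$, and let $\Theta_k\to\Theta$ be rational functions with the same poles and orders as $\Theta$. A \emph{wave sequence} consists of holomorphic maps $\Psi_k:\C\setminus P\to SL_2(\C)$ such that, for each $k$,
\begin{equation}\label{2.1}
\Psi_kC_j\exp(-t_k\Theta_k\sigma_3)\quad\text{is bounded in every }\Sigma_j ,
\end{equation}
and such that $\log\|\Psi_k\|\ll t_k$ on some fixed arc. No uniformity in $k$ is required in \eqref{2.1}.

\subsection{Hyperelliptic curve and Boutroux equations}\label{ssc2.2}
Let $\mu^2$ be a rational function of $\lambda$ whose poles outside $P$ are simple and lie in $E$. Let $\Pi$ be the compact Riemann surface of $\mu$, which is a pair of spheres if $\mu$ is rational. We require that $\mu\,d\lambda\mp d\Theta$ be holomorphic at the two points over each $p\in P$, and that the \emph{Boutroux equations}
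\begin{equation}\label{2.2}
\re\int_{\mathbf c}\mu\,d\lambda=0\qquad\text{for every cycle $\mathbf c$ on $\Pi$}
\end{equation}
hold. Then $H=\re\int\mu\,d\lambda$ is single-valued. We take it odd under the exchange of sheets, so that $h=|H|$ is a continuous function on $\C\setminus P$.

A \emph{$g$-function} is such an $h$, together with a single-valued branch $f_*$ on each component of $\{h>0\}\setminus E$, subject to two conditions.

(G1) On each $\ell_j$, near $p$, the line $f_*$ is spanned by the recessive column.

(G2) The branches $f_*$ on the two sides of an arc of $\{h=0\}$ are not continuations of each other across it.

Let $Z_0$ be the set of points of $\{h=0\}$ which lie in $E$, or at which two distinct adjacent branches $f_*$ take the same value. It is finite, because near $P$ the adjacent branches are the two columns of a matrix $C_j$.

A \emph{frame} is a holomorphic $SL_2(\C)$-valued matrix $C=(v_1,v_2)$ on a disc, with a harmonic determination of $H$ there, such that $v_1$ spans $f_*$ where $H<0$ and $v_2$ spans $f_*$ where $H>0$. In a frame $\mu$ denotes $2\partial H$. Near $p$ the matrices $C_j$ are frames.

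\subsection{Main theorems}\label{ssc2.3}
For a smooth solution of \eqref{1.1} or \eqref{1.3}, let $\Psi(\lambda;x,t)$ solve the Lax pair with $\Psi(\lambda;0,0)=I$. A solution on $\R^2$ is called \emph{finite-gap} if there is a non-zero traceless matrix $L(\lambda;x,t)$, polynomial of bounded degree in $\lambda$ and Hermitian for real $\lambda$, such that
\begin{equation}\label{2.3}
\Psi^{-1}L\Psi\quad\text{is independent of }(x,t).
\end{equation}
If $\det L$ has simple zeros, these are the quasi-periodic solutions expressed by $\vartheta$-functions \cite{BBEIM}. Multiple zeros allow solitons and breathers on such backgrounds.

Consider smooth Cauchy data at $t=0$ which agree, for $\pm x\ge l$, with those of finite-gap solutions having matrices $L_\pm$. Let $E$ be the set of zeros of odd order of $\det L_+$ or of $\det L_-$. Section \ref{sc3} constructs monodromy data whose branches are the eigenlines of
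\begin{equation}\label{2.4}
\Lambda_\pm(\lambda)=(\Psi^{-1}L_\pm\Psi)(\lambda;\pm l,0).
\end{equation}
Thus the branches are determined by the Cauchy data.

\begin{thm}\label{thm2.1}
Let $(Q,S)$ be the solution of \eqref{1.1} with such Cauchy data, for example a solution of the sine-Gordon equation. For $-1<\xi<1$ put
$$\Theta_\xi=\tfrac i4\bigl((1+\xi)\lambda+(1-\xi)\lambda^{-1}\bigr).$$

$(1)$ There is exactly one $g$-function $h_\xi$ for $\Theta_\xi$ vanishing on the real axis. The corresponding rational function $\mu_\xi^2$ is continuous in $\xi$.

$(2)$ If $t_k\to+\infty$ and $x_k/t_k\to\xi$, then the translates of the solution by $(x_k,t_k)$ are precompact in $C^\infty_{\mathrm{loc}}(\R^2)$, and every limit is a finite-gap solution. More precisely, for the limit, \eqref{2.3} is satisfied by a traceless matrix $\A(\lambda;x,t)$, rational in $\lambda$, with
$$-\det\A=\mu_\xi^2 .$$
The matrix $\A/\mu_\xi$ is holomorphic at $P$, and the poles of $\A$ outside $P$ are simple and lie in $Z_0$.
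\end{thm}

\begin{thm}\label{thm2.2}
Equation \eqref{1.3} with such Cauchy data has a global smooth solution for $t\ge0$, which differs from the backgrounds by functions of Schwartz class at $x=\pm\infty$. For this solution, assertions $(1)$ and $(2)$ of Theorem $\ref{thm2.1}$ hold for every $\xi\in\R$, with $\Theta_\xi=-i(\xi\lambda+2\lambda^2)$.
\end{thm}

The genus of $\Pi$ is at most $|E|+1$ in Theorem \ref{thm2.1} and at most $|E|$ in Theorem \ref{thm2.2}. Solitons can appear in the limit only for the reasons excluded in the next statement.

\begin{cor}\label{cor2.3}
Suppose that every non-real point of $Z_0$ is a pole of $\mu_\xi^2$, and that every non-real zero of $\mu_\xi^2$ on $\{h_\xi=0\}$ is simple. Then every limit in Theorems $\ref{thm2.1}$ and $\ref{thm2.2}$ has a matrix $L$ whose determinant has simple zeros, located at the branch points of $\Pi$. Hence it is a $\vartheta$-function solution on $\Pi$.
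\end{cor}

These results are consequences of the following theorem, in which no reality condition is imposed. For a frame $C$ put $M_k=\Psi_kC\sigma_3C^{-1}\Psi_k^{-1}$.

\begin{thm}\label{thm2.4}
Every wave sequence has a subsequence with the following properties.

$(1)$ There are a $g$-function $h$ and a constant $c\ge0$ such that $t_k^{-1}\log\|\Psi_k\|\to h+c$ in $L^1_{\mathrm{loc}}(\C\setminus P)$. All $g$-functions for the given $\Theta$ and monodromy data have the same $\mu^2$.

$(2)$ Either $\|M_k\|\to\infty$ outside a finite set, or there is a traceless rational matrix $\A(\lambda)$ with $-\det\A=\mu^2$ such that, locally uniformly in every frame,
\begin{equation}\label{2.5}
M_k\to\A/\mu,\qquad t_k^{-1}\partial(\Psi_kC)\,(\Psi_kC)^{-1}\to\A .
\end{equation}
In the latter case the poles of $\A$ outside $P$ are simple and lie in $Z_0$, and $\A/\mu$ is holomorphic at each $p\in P$. Its Taylor coefficients at $p$ are the limits of the coefficients of the asymptotic expansion of $M_k$ in the frames $C_j$.

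$(3)$ If $\Psi_k$ is uniformly bounded on some arc, the latter case occurs.
\end{thm}

\begin{rem}
The ratio $x_k/t_k$ may tend to $\xi$ at any rate, so the theorems cover the transition zones where the genus changes. They do not give the phase shift of the limiting wave or a rate of convergence, both of which are obtained in \cite{Sh} for the Painlev\'e equation. For \eqref{1.1} the solution equals the backgrounds in $|x|\ge t+l$, and the two directions $\xi=\pm1$ are not treated.
\end{rem}

\section{Lax pairs and monodromy data}\label{sc3}
\subsection{Local solution around a pole}
\begin{lem}\label{lem3.1}
Let $K>0$. For sufficiently small $\rho$ and large $k$, in $|\zeta|\le\rho$ we have
\begin{equation}\label{3.1}
\Psi_kC_j\exp(-t_k\Theta_k\sigma_3)=Y_kR_k\quad\text{in }\Sigma_j .
\end{equation}
Here $Y_k$ is holomorphic and unimodular in the whole disc, and $R_k=I+O(e^{-Kt_k})$ uniformly. Moreover $R_k\sim I+\sum_{n\ge1}R_{k,n}\zeta^n$ as $\zeta\to0$, with $R_{k,n}\ll e^{-Kt_k}$ for each $n$.
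\end{lem}
\begin{proof}
By (M1), the jump of the left-hand side across $\ell_j$ is $I+O(\exp(-c_1t_k|\zeta|^{-d}))$ for some $c_1>0$. By Cauchy's estimate the same bound, with a smaller $c_1$, holds for each derivative of the off-diagonal entry. Multiply this entry by a smooth cut-off equal to $1$ for $|\zeta|\le2\rho$ and to $0$ for $|\zeta|\ge3\rho$. For small $\rho$ the resulting Riemann--Hilbert problem is solved by a Neumann series in a H\"older space, with $\det R_k=1$. Normalise $R_k(0)=I$. The jumps are flat at $\zeta=0$, so expanding the Cauchy kernel gives the asymptotic series. The quotient $Y_k$ has no jumps and is bounded, hence holomorphic.
\end{proof}

\subsection{The sine-Gordon system}\label{ssc3.2}
System \eqref{1.1} is semilinear hyperbolic, $\|S\|=1$, and $Q$ grows at most linearly along characteristics. Hence the Cauchy problem has a global smooth solution. It equals the right background in the wedge $X\ge l/2$, $T\le-l/2$, and the left background in the wedge $X\le-l/2$, $T\ge l/2$.

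By \eqref{2.3}, $\det L_\pm$ does not depend on $(x,t)$, the highest coefficient of $L_\pm$ commutes with $\sigma_3$, and the lowest commutes with $S$. So, for suitable square roots,
$$M^\infty=\frac{L_+}{\sqrt{-\det L_+}}=\sigma_3+O(\lambda^{-1}),\qquad M^0=\frac{L_-}{\sqrt{-\det L_-}}=S+O(\lambda)$$
are holomorphic in fixed discs around $\infty$ and $0$ in the respective wedges.

Diagonalise $M^\infty$ at one point of the right wedge by a unimodular matrix holomorphic at $\infty$. Choose $C_\infty(\lambda)$ so that $G=\Psi C_\infty\exp(-\frac i2\lambda X\sigma_3)$ equals this matrix at that point. In the wedge $G\sigma_3G^{-1}=M^\infty$, and therefore
\begin{equation}\label{3.2}
G_X=\bigl(\tfrac i2\lambda(\sigma_3-M^\infty)+Q\bigr)G,\qquad G_T=\tfrac i2\lambda^{-1}SG .
\end{equation}
Both coefficients are holomorphic at $\lambda=\infty$, so $G$ is holomorphic there throughout the wedge. The second equation holds everywhere, so the same is true for all $X\ge l/2$. Exchanging the roles of $X$ and $T$, we find $C_0(\lambda)$ such that $\Psi C_0\exp(-\frac i2\lambda^{-1}T\sigma_3)$ is holomorphic at $\lambda=0$ for all $T\ge l/2$.

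Take $C_{\infty,j}=C_\infty$ and $C_{0,j}=C_0$. Then (M1) is trivial. The columns are eigenvectors of the matrices \eqref{2.4}, which are holomorphic in $\C\setminus\{0\}$, and (M2) follows. Since $t\Theta_{x/t}=\frac i2(\lambda X+\lambda^{-1}T)$, condition \eqref{2.1} holds for $X,T\ge l/2$.

\subsection{The nonlinear Schr\"odinger equation}
The matrices $L_\pm$ are Hermitian on the real axis and have constant determinants. So their coefficients are bounded, and so are the backgrounds $q_\pm$ with all derivatives. As in \eqref{3.2}, the backgrounds have unimodular solutions
$$\Phi^0_\pm=(I+O(\lambda^{-1}))\exp(t\Theta\sigma_3),\qquad \Theta=\Theta_{x/t},$$
holomorphic for large $\lambda$, whose columns $\Phi^0_{\pm,j}$ are eigenvectors of $L_\pm$. The columns make angles $O(\lambda^{-1})$ with the coordinate axes, uniformly in $(x,t)$. Since the Lax pair is skew-Hermitian for real $\lambda$,
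\begin{equation}\label{3.3}
\partial_x\log\|\Phi^0_{\pm,j}\|=(-1)^{j-1}(1+O(\lambda^{-2}))\,\im\lambda,\qquad
\partial_t\log\|\Phi^0_{\pm,j}\|\ll|\lambda\,\im\lambda| .
\end{equation}

Let $\chi(x)$ be a smooth step from $0$ to $1$. The usual energy estimates for $q-\chi q_+-(1-\chi)q_-$ give a local solution in the Schwartz class, which continues as long as $\sup_x|q|$ stays bounded. Put
$$V_\pm=(v_{\pm,1},v_{\pm,2})=(\Psi^{-1}\Phi^0_\pm)(\lambda;\pm l,0).$$
These matrices are holomorphic for large $\lambda$ and of exponential type, and their columns are eigenvectors of the entire matrices \eqref{2.4}.

By \eqref{3.3}, the standard Volterra equations with kernel $\Phi^0_\pm(x)\Phi^0_\pm(y)^{-1}$ define Jost solutions of \eqref{1.4} for large $\lambda$ in the closed half-planes; compare \cite{BLS1}. Evaluating them at $t=0$ identifies them with the vectors $\Psi v_{\pm,j}$. One integration by parts gives
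\begin{equation}\label{3.4}
\begin{aligned}
\Psi\,(v_{-,1},v_{+,2})&=(I+O(\lambda^{-1}))\exp(t\Theta\sigma_3),&&\im\lambda\ge0,\\
\Psi\,(v_{+,1},v_{-,2})&=(I+O(\lambda^{-1}))\exp(t\Theta\sigma_3),&&\im\lambda\le0 .
\end{aligned}
\end{equation}
Write $v_{-,1}=av_{+,1}+bv_{+,2}$ and $v_{-,2}=\tilde bv_{+,1}+\tilde av_{+,2}$. Then $a$ and $\tilde a$ are $1+O(\lambda^{-1})$ in the upper and lower half-planes respectively. The formal diagonalisation of the $x$-equation is local in $q$, and so agrees at $x=\pm l$ with that of the backgrounds. Using it on $[-l,l]$ at $t=0$, we get
\begin{equation}\label{3.5}
b,\ \tilde b\ll|\lambda|^{-2}e^{2l|\im\lambda|}.
\end{equation}

The rays $\ell_j$ are the four diagonals. In the right, upper, left and lower sectors take, respectively,
$$(v_{+,1},v_{+,2}),\quad(a^{-1}v_{-,1},v_{+,2}),\quad(v_{-,1},v_{-,2}),\quad(v_{+,1},\tilde a^{-1}v_{-,2}).$$
Since $\re t\Theta=(x+4t\,\re\lambda)\,\im\lambda$, formulas \eqref{3.4} and \eqref{3.5} give \eqref{2.1} for $t>0$. The four transition matrices are triangular of the type required in (M1), except for diagonal factors $a^{\pm\sigma_3}$ and $\tilde a^{\pm\sigma_3}$ on the two left diagonals. We remove these by multiplying on the right by $\delta^{\sigma_3}$, where $\log\delta$ is the bounded Cauchy integral with the jumps $\pm\log a$ and $\pm\log\tilde a$ on those rays. This gives monodromy data.

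\begin{prop}\label{prop3.2}
The solution of \eqref{1.3} exists for all $t\ge0$.
\end{prop}
\begin{proof}
Suppose that it exists on $[0,t^*)$ with $t^*<\infty$. We bound $q$ for $t^*/2\le t<t^*$.

Put $\mathcal N=\Psi V_+\mathcal K(\Phi^0_+)^{-1}$. Here $\mathcal K=I$ for $|\lambda|<r$, while for $|\lambda|>r$ it equals
$$\begin{pmatrix}1&0\\b/a&1\end{pmatrix}\ \text{ if }\im\lambda>0,\qquad\begin{pmatrix}1&\tilde b/\tilde a\\0&1\end{pmatrix}\ \text{ if }\im\lambda<0.$$
The product $V_+(\Phi^0_+)^{-1}$ is entire, so $\mathcal N$ is sectionally holomorphic, and $\mathcal N=I+O(\lambda^{-1})$ by \eqref{3.4}. By \eqref{3.3} and \eqref{3.5}, its jumps on the circle and the two real half-lines are $I+O(\lambda^{-2})$, provided that $x\ge c_1r$ with $c_1=c_1(t^*)$. For a fixed large $r$ this is a small-norm problem. Hence the coefficient of $\lambda^{-1}$ in $\mathcal N$ is bounded. Its $(1,2)$-entry is $(q-q_+)/2i$, so $q$ is bounded for large positive $x$. Large negative $x$ is symmetric.

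For bounded $x$ the proof of Lemma \ref{lem3.1} applies with a fixed small $\rho$, and gives \eqref{3.1} with $R^{\pm1}$ and its first coefficient bounded. Let $m=\max_{|\lambda|\le1/\rho}\|\Psi\|$. The maximum principle gives $Y\ll m$, and hence $\Psi\ll m$ for $|\lambda|\le2/\rho$. Since $\|\Psi\|=1$ on the real axis, the two-constants theorem gives $m\ll m^{1-\omega}$ with $\omega>0$. So $m$ and $Y$ are bounded. The function $q$ is read off from the first coefficient of $YR$, and is bounded too.
\end{proof}

\subsection{Recovery of the solution}\label{ssc3.4}
In both problems $M=\Psi C_j\sigma_3C_j^{-1}\Psi^{-1}$ has an expansion $\sum M^{(p)}_n\zeta^n$ at each $p\in P$, locally uniformly in $(x,t)$. It satisfies $M^2=I$ and $dM=[d\Psi\,\Psi^{-1},M]$. Integrating in $(x,t)$ and comparing coefficients, we find
$$Q=\tfrac i2M_1^{(\infty)},\quad S=M_0^{(0)}\quad\text{for \eqref{1.1}},\qquad Q=-iM_1^{(\infty)}\quad\text{for \eqref{1.3}}.$$
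The same comparison expresses the derivatives of each $M_n^{(p)}$ as polynomials in these coefficients. Consequently every derivative of the solution is a fixed polynomial in finitely many $M_n^{(p)}$.

\section{Construction of the $g$-function}\label{sc4}
We use the following theorem \cite{ES}, \cite{EFS}: \emph{if finitely many functions are subharmonic in a plane domain, and the minimum of any two of them is subharmonic, then the minimum of all of them is subharmonic.}

\begin{prop}\label{prop4.1}
For a wave sequence there is a constant $c_0$ such that, near each $p\in P$,
\begin{equation}\label{4.1}
\|\Psi_kC_j\exp(-t_k\Theta_k\sigma_3)\|\le e^{c_0t_k}\quad\text{in }\Sigma_j .
\end{equation}
Along a subsequence $t_k^{-1}\log\|\Psi_k\|\to h+c$ in $L^1_{\mathrm{loc}}$, with a $g$-function $h$ and a constant $c\ge0$. In every frame, again in $L^1_{\mathrm{loc}}$,
\begin{equation}\label{4.2}
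t_k^{-1}\log\|\Psi_kv_1\|\to c+H,\qquad t_k^{-1}\log\|\Psi_kv_2\|\to c-H .
\end{equation}
\end{prop}
\begin{proof}
{\bf (1)} Apply Lemma \ref{lem3.1} with $K=1$. Let $e^{c_kt_k}$ be the maximum of $\|\Psi_k\|$ outside the discs $|\zeta|<\rho$. By the maximum principle $\log\|Y_k\|\le(c_k+O(1))t_k$. So the subharmonic functions $t_k^{-1}\log\|\Psi_k\|-c_k$ are locally bounded above in $\C\setminus P$. If $c_k\to\infty$ along a subsequence, they tend to $-\infty$ on an arc, and hence locally uniformly. This contradicts the definition of $c_k$. Thus $c_k\ll1$, and \eqref{4.1} follows.

{\bf (2)} On a disc in $\C\setminus(P\cup E)$ there are countably many branches $f$. Each is spanned by a holomorphic vector $v_f$ without zeros. Recall that $\|\Psi_k^{-1}\|=\|\Psi_k\|$. By compactness of subharmonic functions and a diagonal argument, we may assume that
$$t_k^{-1}\log\|\Psi_k\|\to U,\qquad t_k^{-1}\log\|\Psi_kv_f\|\to U_f$$
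in $L^1_{\mathrm{loc}}$, for all discs and branches. The limits are subharmonic, and $|U_f|\le U$. If $f\ne g$, then $\det(v_f,v_g)\not\equiv0$, whence
\begin{equation}\label{4.3}
\max(U_f,U_g)=U .
\end{equation}
These relations hold almost everywhere, and so everywhere by subharmonicity.

The minimum of $U+U_f$ and $U+U_g$ is $U_f+U_g$, which is subharmonic. By the quoted theorem and passage to a decreasing limit, $U+\inf_fU_f$ is subharmonic. It is single-valued on $\C\setminus(P\cup E)$ and lies between $0$ and $2U$. Near $P$ it is at most $2c_0$, by \eqref{4.1} for the two columns of $C_j$. Being bounded, it is a constant $2c\ge0$.

Put $h=U-c$ and $h_f=U_f-c$. Then $\inf_fh_f=-h$ and $h\ge0$. Both $h$ and $-h$ are upper semicontinuous, so $h$ is continuous outside $P\cup E$. Where $h>0$, \eqref{4.3} shows that exactly one branch $f_*$ has $h_f=-h$, while all others have $h_f=h$. The sets $\{h_f<0\}$ are open and disjoint, so $f_*$ is locally the same branch. Consequently $h$ is harmonic on $\{h>0\}\setminus E$, each $h_f$ is continuous, and the positive measure $\Delta h_f$ is carried by $\{h=0\}$.

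{\bf (3)} We claim that $(2\partial h)^2$ is holomorphic outside $P\cup E$. Locally bounded subharmonic functions lie in the Sobolev space $W^{1,2}_{\mathrm{loc}}$. On a small disc put $w_f=\max(-h_f,0)$. Almost everywhere $|\nabla h_f|=|\nabla h|=\sum_g|\nabla w_g|$, and at most one term of the sum is non-zero.

Let $\varphi_s=\mathrm{id}+s\eta$, with $\eta$ smooth and compactly supported in the disc, and let $s$ be small. Since $w_f=0$ on the support of $\Delta h_f$,
$$-\int\nabla h_f\cdot\nabla(w_f\circ\varphi_s-w_f)=\int (w_f\circ\varphi_s)\,\Delta h_f\ge0 .$$
Hence $\int|\nabla w_f|^2\le\int|\nabla h|\,|\nabla(w_f\circ\varphi_s)|$. Summing over $f$ and using the Schwarz inequality, we get
$$\int|\nabla h|^2\le\int|\nabla(h\circ\varphi_s)|^2 .$$
Differentiation at $s=0$ gives $\re\int(\partial h)^2\,\bar\partial\eta=0$ for all $\eta$. The claim follows from Weyl's lemma. Put $\mu^2=(2\partial h)^2$.

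{\bf (4)} By \eqref{4.1}, the two columns of $C_j$ satisfy $h_f\le\re\Theta+O(1)$ and $h_g\le-\re\Theta+O(1)$ in $\Sigma_j$. Therefore $h=|\re\Theta|+O(1)$ near $P$, and (G1) holds. In particular $\mu^2\not\equiv0$.

Near a point where $\mu\ne0$, use the coordinate $z=\int\mu\,d\lambda$. Then $h$ and all $h_f$ depend only on $\re z$, and are convex with slopes $\pm1$. So near a zero of $h$ we have $h=|\re z-\mathrm{const}|$. The branches $f_*$ on the two sides differ, since otherwise some $h_f$ would be concave with a corner. This is (G2). It also shows that $h=|H|$ for a single-valued odd function $H$ on the double cover, with $dH=\re\mu\,d\lambda$.

The function $U$ is subharmonic and bounded near $E$. So $\mu^2$ is integrable there, and has at most simple poles. Near $p$ we have $h\ll|\zeta|^{-d}$. Caccioppoli's inequality on dyadic annuli then shows that $\mu^2$ has only a pole at $p$. Thus $\mu^2$ is rational, and \eqref{2.2} holds.

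In a narrow sector around $\ell_j$ the function $h\mp\re\Theta$ is bounded and harmonic. So $\mu\,d\lambda\mp d\Theta$ has at most a simple pole at $p$, with a purely imaginary residue. By \eqref{2.2} this residue is real, and hence zero. Thus $h$ is a $g$-function.

Finally consider a frame where, say, $H<0$. The first relation in \eqref{4.2} holds because $v_1$ spans $f_*$. As in \eqref{4.3}, the maximum of the two limits is $U$, and this gives the second.
\end{proof}

\section{Counting the zeros}\label{sc5}
\subsection{A local inequality}
For a holomorphic row $(\psi_1,\psi_2)$ the Wronskian is holomorphic, and so has non-negative winding number. The following substitute is adapted to finitely many moving lines, which may collide at the origin.

\begin{lem}\label{lem5.1}
Let $f_1,\dots,f_n$ be distinct germs of holomorphic functions at $\zeta=0$. There are a disc $D$ centred at $0$ and a locally Lipschitz function $F(\zeta,w)$ on $(D\setminus\{0\})\times\C$, vanishing for $|w|$ larger than a constant, with the following properties.

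$(1)$ $f_i'=F(\zeta,f_i)$ for all $i$.

$(2)$ Let $G\ni0$ be a Jordan domain with $\overline G\subset D$, and let $\psi_1,\psi_2$ be holomorphic near $\overline G$. Put
$$w=-\psi_2/\psi_1,\qquad W=\psi_1^2\bigl(w'-F(\zeta,w)\bigr).$$
If $W\ne0$ on $\partial G$, then its winding number along $\partial G$ is at least $-1$. It is at least $0$ if the values $f_i(0)$ are distinct.
\end{lem}
\begin{proof}
We construct $F$ so that a local holomorphic solution of $w'=F(\zeta,w)$ passes through every point. We use induction on the largest order of vanishing of the differences $f_i-f_j$.

Suppose that the values $f_i(0)$ are distinct. Take a smooth function $\beta$ with small support and $\beta(0)=1$. For small $\zeta$ the graphs of
$$\zeta\mapsto\omega+\sum_i\beta(\omega-f_i(0))\,(f_i(\zeta)-f_i(0)),\qquad\omega\in\C,$$
form a smooth foliation. Let $F$ be its slope. In this case $F$ is defined also at $\zeta=0$.

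In general let $\gamma$ run through the values $f_i(0)$. For each $\gamma$, the induction hypothesis applies to the germs $(f_i-\gamma)/\zeta$ with $f_i(0)=\gamma$. It gives a function $F_\gamma$ vanishing for $|\omega|\ge r_\gamma$, and we take $r_\gamma$ larger than the moduli of these germs. Choose $r$ so that the discs $|w-\gamma|\le r$ are disjoint, and shrink $D$ so that $r_\gamma|\zeta|<r$. With $\omega=(w-\gamma)/\zeta$, set
$$F=\begin{cases}\omega+\zeta F_\gamma(\zeta,\omega)&\text{if }|w-\gamma|\le r_\gamma|\zeta|,\\
\chi\,\omega&\text{if }r_\gamma|\zeta|\le|w-\gamma|\le r,\end{cases}
\qquad\chi=\frac{\log(|w-\gamma|/r)}{\log(r_\gamma|\zeta|/r)},$$
and set $F=0$ outside these discs. The pieces agree on their common boundaries. The solutions in the first region come from those for $F_\gamma$. In the second region they are $w=\gamma+\mathrm{const}\cdot\zeta^\chi$, along which $\chi$ is constant. This completes the construction, and (1) is clear.

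To prove (2) we may perturb $\psi_1,\psi_2$ slightly. So assume that they have no common zero, that $w(0)$ is finite, and that $|w(0)-\gamma|\ne0,r$ for all $\gamma$. Near a pole of $w$ the function $W$ is holomorphic. At any other zero $\zeta_0\ne0$ of $W$, let $\tilde w$ be the local solution through $(\zeta_0,w(\zeta_0))$. Either $W\equiv0$ near $\zeta_0$, or $w-\tilde w=\alpha(\zeta-\zeta_0)^m+\cdots$ with $\alpha\ne0$ and $m\ge2$. In the second case the Lipschitz property gives
$$W=\psi_1^2\bigl(m\alpha(\zeta-\zeta_0)^{m-1}+O(|\zeta-\zeta_0|^m)\bigr),$$
so the zero is isolated and has positive index. Thus the set of non-isolated zeros is open and closed in $G\setminus\{0\}$, and is therefore empty. It follows that the winding number along $\partial G$ is at least that along a small circle around $0$.

If the values $f_i(0)$ are distinct, the same argument applies at $0$, and the latter number is non-negative. In the general case either $F=0$ near $(0,w(0))$, with the same conclusion, or $0<|w(0)-\gamma|<r$ for some $\gamma$. Then $W=\psi_1^2(w-\gamma)\zeta^{-1}(O(\zeta)-\chi)$, where $\chi$ is positive and of exact order $1/\log|\zeta|^{-1}$. The winding number is $-1$.
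\end{proof}

\subsection{Exceptional sets}
Let $\operatorname{an}(B)$ denote the analytic capacity of a compact set $B$. It is at most the logarithmic capacity, and for a continuum it is at least a quarter of the diameter. We use two theorems of Tolsa \cite[Chapters 4 and 6]{To}. First, the capacity of a finite union is at most an absolute constant times the sum of the capacities. Second, the set where the maximal Cauchy transform of a measure $\nu$ is at least $s$ has capacity $O(\|\nu\|/s)$.

\begin{lem}\label{lem5.2}
Let $s_k$ be holomorphic in a disc, and suppose that $t_k^{-1}\log|s_k|$ tends in $L^1_{\mathrm{loc}}$ to a harmonic function $v$. Then on any smaller disc
$$t_k^{-1}\log|s_k|\to v,\qquad t_k^{-1}s_k'/s_k\to2\partial v$$
uniformly outside compact sets $B_k$ with $\operatorname{an}(B_k)\to0$.
\end{lem}
\begin{proof}
In an intermediate disc $s_k$ has $n_k=o(t_k)$ zeros. Write $s_k=\pi_ke^{g_k}$ there, with $\pi_k$ a monic polynomial of degree $n_k$. Then $t_k^{-1}\re g_k\to v$ locally uniformly with derivatives. Put $\varepsilon_k=((n_k+1)/t_k)^{1/2}$ and
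$$B_k=\{|\pi_k'/\pi_k|\ge\varepsilon_kt_k\}\cup\{|\pi_k|\le e^{-\varepsilon_kt_k}\}.$$
The first set has analytic capacity $O(\varepsilon_k)$. The second has logarithmic capacity at most $e^{-1/\varepsilon_k}$.
\end{proof}

\subsection{The global count}
Fix a subsequence as in Proposition \ref{prop4.1}, with $\sum t_k^{-1}<\infty$. Let $Z$ be the union of $E$, $Z_0$ and the zeros of $\mu^2$. Every point outside $P\cup Z$ has a frame.

Consider two frames on overlapping discs. Replacing $(v_1,v_2,H)$ by $(v_2,-v_1,-H)$ if necessary, we may assume that they have the same $H$. If $H$ changes sign on the overlap, their columns are proportional. Otherwise, say for $H<0$,
\begin{equation}\label{5.1}
\tilde v_1=\alpha v_1,\qquad\tilde v_2=\alpha^{-1}v_2+\beta v_1
\end{equation}
with holomorphic functions $\alpha\ne0$ and $\beta$ independent of $k$.

For a constant unit row $\rr$ and a frame, put $(s_1,s_2)=\rr\Psi_kC$. The mean of $\log(|\rr v|/\|v\|)$ over $\rr$ is a finite constant independent of $v$. By Fubini's theorem and \eqref{4.2}, almost every $\rr$ therefore satisfies
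\begin{equation}\label{5.2}
t_k^{-1}\log|s_1|\to c+H,\qquad t_k^{-1}\log|s_2|\to c-H\qquad\text{in }L^1_{\mathrm{loc}}
\end{equation}
in a countable covering family of frames. By \eqref{5.1} this then holds in every frame. Fix such a row, and put $N=|Z|+\sum_{p\in P}(d_p+1)-2$.

\begin{prop}\label{prop5.3}
Take finitely many disjoint closed discs in $\C\setminus(P\cup Z)$, each lying in the domain of a chosen frame. For large $k$, the total number of zeros of $s_1s_2$ in these discs is at most $N$.
\end{prop}
\begin{proof}
Around each $z\in Z\cup P$ take a small disc disjoint from the given ones. For $z\in P$ let it lie inside a disc of Lemma \ref{lem3.1} with $K>2c_0$. Cover the complement of these discs by finitely many frames. Include the given frames, the $C_j$ along the circles around $P$, and the frames specified in (3) below. Shrinking their domains slightly, apply Lemma \ref{lem5.2} to all the functions $s_1,s_2$.

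The union of the exceptional sets has analytic capacity $o(1)$, so its components have diameter $o(1)$. Hence it lies in the interior of finitely many disjoint closed polygonal Jordan domains of diameter $o(1)$, which we call holes. Deform the circle around each $z$ by $o(1)$ into a Jordan curve $\partial G_z$ that avoids the holes. We disregard the holes inside the domains $G_z$.

Outside the holes and the $G_z$, the functions $\mu s_1s_2$ belonging to different frames agree up to a factor $1+o(1)$. Indeed $\mu s_1s_2$ is unchanged by the exchange of columns, and in \eqref{5.1} the ratio $s_1/s_2$ is exponentially small. A partition of unity joins these functions into a continuous function $a_k$ without zeros. The indices of the form $a_k\,d\lambda$ around the holes and the $G_z$, computed in local coordinates, have sum $-2$. We estimate them in turn.

{\bf (1)} The index around a hole is the number of zeros of $s_1s_2$ in it, in any of our frames containing it. In particular it is non-negative. All the zeros to be counted lie in holes.

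{\bf (2)} Let $z=p\in P$, and put
$$(y_1,y_2)=\rr Y_k=(s_1e^{-t_k\Theta_k},\,s_2e^{t_k\Theta_k})R_k^{-1}.$$
On $\partial G_p$ both entries of the last row are at most $e^{c_0t_k}$ in modulus. Their product is at least $e^{-o(t_k)}$ in modulus, because $c\ge0$. Since $K>2c_0$, we get $y_1y_2=s_1s_2(1+o(1))$. The function $y_1y_2$ is holomorphic in $G_p$, so the index is at least $-(d_p+1)$.

{\bf (3)} Let $z\in Z$. Only finitely many branches $f_*$ are adjacent to $z$. By (M2) they become single-valued in $\zeta=(\lambda-z)^{1/e}$ for some $e\ge1$. Take these germs with their conjugates. If there is only one, add a constant line with a different value at $z$. After a constant unimodular change of basis, the lines are spanned by vectors ${}^T(f_i,1)$ with $f_i$ holomorphic at $\zeta=0$.

Each point of a small circle around $z$ has a frame formed by two of these lines, say $v_i=(f_1-f_2)^{-1/2}\,{}^T(f_i,1)$ for $i=1,2$. Let $F$, $w$ and $W$ be as in Lemma \ref{lem5.1}, with $(\psi_1,\psi_2)=\rr\Psi_k$. Then $s_i=(f_1-f_2)^{-1/2}\psi_1(f_i-w)$, and hence
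$$\frac{d}{d\zeta}\log\frac{s_1}{s_2}=\frac{W}{s_1s_2}+\frac{F(\zeta,w)-f_1'}{w-f_1}-\frac{F(\zeta,w)-f_2'}{w-f_2}.$$
The last two terms are bounded near the circle, by the Lipschitz property. On $\partial G_z$ the left-hand side is $2t_k\mu\,(d\lambda/d\zeta)(1+o(1))$, by Lemma \ref{lem5.2}. Thus
$$W\,d\zeta=2t_k(1+o(1))\,a_k\,d\lambda$$
on the lift of $\partial G_z$. If $n_z$ is the index at $z$, Lemma \ref{lem5.1} gives $e(n_z+1)-1\ge-1$. If $z\notin Z_0$, then $e=1$ and the values $f_i(0)$ are distinct. Therefore
\begin{equation}\label{5.6}
n_z\ge-1,\qquad\text{and}\quad n_z\ge0\ \text{ if }z\notin Z_0 .
\end{equation}
Adding these estimates proves the proposition.
\end{proof}

\section{Proofs of the main theorems}\label{sc7}
\subsection{Proof of Theorem \ref{thm2.4}}
Assertion (1) consists of Proposition \ref{prop4.1} and Proposition \ref{prop8.1} below.

To prove (2), choose three pairwise independent rows $\rr_1,\rr_2,\rr_3$ satisfying \eqref{5.2}. Choose also a locally finite covering of $\C\setminus(P\cup Z)$ by frames, each extending to a larger disc. By Proposition \ref{prop5.3}, after passing to a subsequence, the zeros of all the corresponding functions $s_1s_2$ accumulate only on a set $Z'$ of at most $3N$ points. Outside $Z\cup Z'$ the convergence in \eqref{5.2} is locally uniform with derivatives.

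Let $m_{k,i}(\lambda)\in P^1(\C)$ be the line spanned by $\Psi_kv_i$. On compact sets disjoint from $Z\cup Z'$, these maps eventually omit the three values $\ker\rr_\nu$. By Montel's theorem we may assume that $m_{k,i}\to m_i$. In the situation of \eqref{5.1},
$$\rr_\nu\Psi_k\tilde v_2=\alpha^{-1}\rr_\nu\Psi_kv_2\,(1+o(1)),\qquad\nu=1,2,$$
so the limits do not depend on the frame. Thus $m_1$ and $m_2$ are the two determinations of a holomorphic map defined on $\Pi$ minus a finite set. On each component of $\Pi$ this map is constant or omits three values. By Picard's theorem it is meromorphic on $\Pi$.

The involution $M_k$ has the eigenlines $m_{k,1}$ and $m_{k,2}$. If $m_1\equiv m_2$, then $\|M_k\|\to\infty$ outside a finite set. This is impossible when $\Psi_k$ is bounded on an arc, which proves (3).

Suppose that $m_1\not\equiv m_2$. Then $M_k$ converges outside a finite set to a matrix $M$, which is meromorphic on $\Pi$ and odd under the exchange of sheets. By the maximum principle it converges throughout the domain of any frame. The matrix $\A=\mu M$ is rational and traceless, and $-\det\A=\mu^2$.

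Choose $\rr_\nu$ whose kernel is not identically $m_1$ or $m_2$, and write $\Psi_kC=\Xi_k\operatorname{diag}(s_1,s_2)$. Outside a finite set $\Xi_k$ converges to an invertible matrix. Hence
$$t_k^{-1}\partial(\Psi_kC)(\Psi_kC)^{-1}=t_k^{-1}\Xi_k'\Xi_k^{-1}+\Xi_k\operatorname{diag}\Bigl(\frac{s_1'}{t_ks_1},\frac{s_2'}{t_ks_2}\Bigr)\Xi_k^{-1}\to\mu M .$$
The maximum principle removes the finite set, and \eqref{2.5} follows. In particular $\A$ is holomorphic outside $P\cup Z$.

For $\rr=(r_1,r_2)$ put $\rr^\perp={}^T(-r_2,r_1)$. Then $\rr M_k\rr^\perp=-2s_1s_2$. So $a_k\to-\frac12\rr_\nu\A\rr_\nu^\perp$ near all small circles around $z\in Z$. By \eqref{5.6}, each of these three rational functions has at most a simple pole at $z$, and has none if $z\notin Z_0$. They determine the traceless matrix $\A$ linearly, which proves the assertion on its poles.

Finally apply Lemma \ref{lem3.1} with $K>2c_0$. By \eqref{4.1}, $Y_k\ll e^{c_0t_k}$. So the difference between $M_k=Y_kR_k\sigma_3R_k^{-1}Y_k^{-1}$ and the holomorphic matrix $Y_k\sigma_3Y_k^{-1}$ tends to zero, and so does each coefficient of its expansion. Thus $Y_k\sigma_3Y_k^{-1}\to M$ on a circle around $p$, and hence inside it. This completes the proof. \qed

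\subsection{Proofs of Theorems \ref{thm2.1} and \ref{thm2.2}}
Let $t_k\to\infty$ and $x_k/t_k\to\xi$. By Section \ref{sc3}, $\Psi_k=\Psi(\cdot\,;x_k,t_k)$ is a wave sequence. It is unitary on the real axis, so Theorem \ref{thm2.4} applies with \eqref{2.5}.

Outside a polar set, $h+c$ is the upper limit of $t_k^{-1}\log\|\Psi_k\|$. Hence $c=0$, and $h=0$ on the real axis. A $g$-function with the latter property is unique. Indeed, $\mu^2$ is unique, and it determines $h$ up to the choice of one constant when $\Pi$ is disconnected. By the maximum principle each component of $\{h>0\}$ contains the end of some ray $\ell_j$, so $f_*$ is determined by (G1). Thus, for every such sequence,
\begin{equation}\label{7.1}
t_k^{-1}\log\|\Psi(\cdot\,;x_k,t_k)\|\to h_\xi\quad\text{in }L^1_{\mathrm{loc}} .
\end{equation}
The continuity of $\mu_\xi^2$ is Proposition \ref{prop8.2}.

By Theorem \ref{thm2.4}, each coefficient $M_n^{(p)}(x_k,t_k)$ converges along a subsequence of any given subsequence, and so is bounded. The same holds after any bounded displacement of the points $(x_k,t_k)$. By Section \ref{ssc3.4}, the translates are therefore bounded with all derivatives on compact sets. Hence they are precompact in $C^\infty_{\mathrm{loc}}$.

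Take a convergent subsequence for which \eqref{2.5} also holds, and let $\Psi_\infty(\lambda;x,t)$ be the normalised wave function of the limit. Then
$$\Psi(\lambda;x_k+x,t_k+t)\,\Psi_k(\lambda)^{-1}\to\Psi_\infty(\lambda;x,t).$$
The displaced sequence has the same $g$-function and frames, and its matrices $M_k$ converge to $\Psi_\infty(\A/\mu_\xi)\Psi_\infty^{-1}$. By Theorem \ref{thm2.4} for this sequence,
$$\A(\lambda;x,t):=\Psi_\infty(\lambda;x,t)\,\A(\lambda)\,\Psi_\infty(\lambda;x,t)^{-1}$$
is rational in $\lambda$ and has the stated singularities. It satisfies \eqref{2.3} by construction.

Clearing the fixed denominator gives a polynomial solution $L$ of \eqref{2.3}. Its adjoint $L^*(\lambda)={}^T\overline{L(\bar\lambda)}$ is also a solution. One of $L+L^*$ and $i(L-L^*)$ is non-zero, so the limit is finite-gap. Together with Proposition \ref{prop3.2}, this proves both theorems. \qed

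\subsection{Proof of Corollary \ref{cor2.3}}
Consider $M=\A/\mu_\xi$. Its expansion at $\infty$ is determined recursively by the Lax equation and $M^2=I$. So $M$ is Hermitian for large real $\lambda$. By analytic continuation it stays Hermitian, and hence bounded, along the real axis. A singular point of $M$ or a branch point of $\Pi$ would make it unbounded, so there is none on the real axis.

Where $h_\xi>0$ there is a frame, and $M$ is holomorphic. By hypothesis and Theorem \ref{thm2.4}, the remaining singular points are simple zeros or simple poles $z$ of $\mu_\xi^2$, and there $M\ll|\lambda-z|^{-1/2}$. Let $y^2=\prod(\lambda-z)$, the product being over the branch points of $\Pi$. Then $L=yM$ is a polynomial, Hermitian on the real axis, and $-\det L=y^2$. \qed

\section{The curve and the Boutroux equations}\label{sc8}
\begin{prop}\label{prop8.1}
Two $g$-functions $h$ and $\tilde h$ for the same $\Theta$ and the same monodromy data have the same $\mu^2$.
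\end{prop}
\begin{proof}
For a branch $f$ put $h_f=-h$ where $f=f_*$, and $h_f=h$ elsewhere. Define $\tilde h_f$ in the same way. By (G2) these functions are subharmonic outside a finite set. Consider the single-valued function $\delta=\sup_f(\tilde h_f-h_f)$.

Near every point outside a finite set there are distinct branches $f,g$ such that $h_f=-h_g$ is harmonic. For any other branch $e$ we have $h_e=\max(h_f,h_g)$ and $\tilde h_e\le\max(\tilde h_f,\tilde h_g)$. So locally
$$\delta=\max(\tilde h_f-h_f,\ \tilde h_g-h_g),$$
which is subharmonic.

Near $P$ the difference $h-\tilde h$ is bounded, and by (G1) the two branches $f_*$ coincide where $h$ is large. So $\delta$ is bounded, and hence constant. On a disc where $h$ and $\tilde h$ are positive, one of the harmonic functions $\pm\tilde h\pm h$ is then constant on an open set. Therefore $(\partial h)^2=(\partial\tilde h)^2$.
\end{proof}

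\begin{prop}\label{prop8.2}
In Theorems $\ref{thm2.1}$ and $\ref{thm2.2}$ the function $\mu_\xi^2$ is continuous in $\xi$.
\end{prop}
\begin{proof}
Let $\xi_n\to\xi$. By \eqref{7.1} we can choose $t_n\ge n$ so that
$$t_n^{-1}\log\|\Psi(\cdot\,;\xi_nt_n,t_n)\|-h_{\xi_n}\to0\quad\text{in }L^1_{\mathrm{loc}}.$$
Applying \eqref{7.1} to this sequence gives $h_{\xi_n}\to h_\xi$ in $L^1_{\mathrm{loc}}$. These functions are non-negative and subharmonic, so they and their Dirichlet integrals are locally bounded. Hence the $\mu^2_{\xi_n}$ are bounded in a finite-dimensional space of rational functions, and the $h_{\xi_n}$ are equicontinuous. On a small disc where $h_\xi>0$ they are therefore eventually harmonic, and converge with derivatives. Thus $\mu^2_{\xi_n}\to\mu_\xi^2$.
\end{proof}

We finally return to the third Painlev\'e equation. Let $w(A,\lambda)^2=\lambda^4-A\lambda^2+1$. By \cite[Proposition ``$A_\phi$ is unique'', Section 8]{Sh}, for each real $\phi$ there is exactly one $A=A_\phi$ such that
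$$\im e^{i\phi}\int_{\mathbf c}\lambda^{-2}w(A,\lambda)\,d\lambda=0\quad\text{for every cycle }\mathbf c .$$
This is the modulus in the elliptic asymptotics of \cite{Sh}. It governs the general problem as well.

\begin{prop}\label{prop8.3}
Let $E=\emptyset$, $0<|\phi|<\pi/2$ and $\Theta=\frac i4e^{i\phi}(\lambda\pm\lambda^{-1})$. Suppose that no column of a matrix $C_{\infty,j}$ continues to a multiple of a column of a matrix $C_{0,j'}$. Then every $g$-function has
$$\mu^2=-\tfrac1{16}e^{2i\phi}\lambda^{-4}\,w(A_\phi,\lambda)^2 .$$
\end{prop}
\begin{proof}
The conditions at $0$ and $\infty$ show that $\mu^2$ has this form with some $A$ in place of $A_\phi$. If $A\ne\pm2$, then \eqref{2.2} gives $A=A_\phi$.

Suppose that $A=\pm2$. Then $H=\re\frac i4e^{i\phi}(\lambda\pm\lambda^{-1})+\mathrm{const}$, with the sign of $A$. Its two critical values differ, because $\sin\phi\cos\phi\ne0$. So one of the sets $\{H>0\}$ and $\{H<0\}$ contains a critical point. That set is the preimage of a half-plane under a map of degree two, and is therefore connected. It contains the end of a ray $\ell_j$ at $0$ and the end of one at $\infty$. By (G1), the branch $f_*$ on it contradicts the hypothesis.
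\end{proof}

\begin{rem}
For sine-Gordon data equal to $0$ modulo $2\pi$ outside $[-l,l]$, the matrix $C_0^{-1}C_\infty$ of Section \ref{ssc3.2} is the scattering matrix. It takes the place of the constant connection matrix in \cite{Sh}. Problem \eqref{2.1} remains meaningful at $x=0$ for the complex time $te^{i\phi}$. If no entry of the scattering matrix vanishes identically, Proposition \ref{prop8.3} shows that every wave sequence in such a direction selects the elliptic curve of the third Painlev\'e transcendents.
\end{rem}

\end{document}
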